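\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\eE}{\mathcal{E}}
\newcommand{\fF}{\mathcal{F}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\sExt}{\mathcal{E}xt}
\DeclareMathOperator{\Eu}{Eu}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\rk}{rk}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmap}{Theorem A'}
\newtheorem*{thmb}{Theorem B}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}
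\newtheorem*{example}{Example}

\title[Non-reduced planar curves and Severi varieties]{Stable sheaves on non-reduced planar curves and the Euler obstructions of Severi varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C$ be a curve on a del Pezzo surface of degree at least two, or a spectral curve of a Hitchin system twisted in degree greater than $2g-2$. We allow $C$ to be reducible and non-reduced. We show that the Euler number of the moduli space of stable sheaves on $C$ is the local Euler obstruction at $C$ of the Severi variety of rational curves. Unless $C$ is a multiple of another curve, each of its local Gopakumar--Vafa invariants is, up to sign, the Euler obstruction of the Severi variety of the corresponding genus.

These formulas come from the characteristic cycles of the perverse sheaves which define the invariants. We find all their components, over the whole base, and all their multiplicities except along multiples of curves of genus at least two. The method is to read a covector on the base as a Calabi--Yau three-fold in which the normalization of $C$ embeds.
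\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a smooth connected quasi-projective complex surface, with canonical bundle $K$. By a \emph{curve} on $S$ we mean any nonzero effective divisor with complete support. Fix a smooth connected open subscheme $\Lambda$ of the Hilbert scheme of curves on $S$, and put $e=-K\cdot C$ for $C\in\Lambda$. For $h\ge 0$ and $m\ge 1$, let
\[
V_h^m=\overline{\{\,C\in\Lambda \mid C=mD,\ D \text{ integral of geometric genus } h\,\}}\subset\Lambda .
\]
The $V_h:=V_h^1$ are the Severi varieties. We assume throughout:

\begin{itemize}
\item[$(*)$] if $D$ is an integral component of a member of $\Lambda$, then either $-K\cdot D\ge 2$, or $-K\cdot D=1$ and the normalization of $D$ is immersed in $S$.
\end{itemize}

There are two main examples. In the \emph{del Pezzo case}, $\Lambda$ is any complete linear system on a del Pezzo surface; if $K^2=1$ we ask that no anticanonical curve have a cusp. In the \emph{Hitchin case}, $S$ is the total space of a line bundle $L$ of degree $>2g-2$ on a smooth projective curve of genus $g$, and $\Lambda=\bigoplus_{i=1}^r\HH^0(L^i)$ is the space of spectral curves of rank $r$.

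Let $M$ be the moduli space of stable one-dimensional sheaves with Euler characteristic $1$ and Fitting support in $\Lambda$. It is smooth of dimension $d=C^2+1$, and the support map $\pi:M\to\Lambda$ is projective. We write $M_C$ for its fibres, and $P_i={}^p\mathcal{H}^i(R\pi_*\QQ[d])$. Following Maulik and Toda \cite{MT}, the local Gopakumar--Vafa invariants $n_h(C)$ are defined by
\begin{equation}\label{eq:def}
\sum_i\chi(P_i|_C)\,y^i=\sum_{h\ge 0}n_h(C)\,z^{2h},\qquad z=y^{1/2}+y^{-1/2}.
\end{equation}
Setting $y=-1$ gives
\begin{equation}\label{eq:zero}
n_0(C)=(-1)^{e-1}\chi(M_C).
\end{equation}

When $C$ is integral, $M_C$ is its compactified Jacobian. The Macdonald formula \cite{MY,MS1} then expresses the $n_h(C)$ through the Hilbert schemes of points:
\begin{equation}\label{eq:hilb}
\sum_{n\ge 0}q^n\chi(C^{[n]})=\sum_h q^{p_a(C)-h}(1-q)^{2h-2}\,(-1)^{e+h-1}n_h(C).
\end{equation}
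Pandharipande asked how one can see the curves which these numbers count. Shende \cite{S}, building on the genus zero theorem of Fantechi, G\"ottsche and van Straten \cite{FGvS}, located them in the singularities of the Severi strata of a versal deformation. In the form given by G\"ottsche and Shende \cite[Theorem 47]{GS}, the answer for an integral curve in a locally versal family is
\begin{equation}\label{eq:main}
n_h(C)=(-1)^{e+h-1}\Eu_{V_h}(C),
\end{equation}
where $\Eu$ is MacPherson's local Euler obstruction.

Linear systems and Hitchin bases also contain non-reduced curves, and there these methods stop. The singularities have no finite dimensional versal deformation, and $M_C$ contains moduli spaces of vector bundles of higher rank. Support theorems \cite{CL,MSh2} present the $P_i$ as intermediate extensions, but do not compute their stalks. Our main result is that Equation (\ref{eq:main}) survives nonetheless.

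\begin{thma}
Let $C\in\Lambda$ be any curve, and let $k$ be the greatest common divisor of the multiplicities of its components.
\begin{enumerate}
\item[(i)] If $k=1$, then $n_h(C)=(-1)^{e+h-1}\Eu_{V_h}(C)$ for every $h$.
\item[(ii)] For any $k$,
\[
\chi(M_C)=\Eu_{V_0}(C),\qquad n_1(C)=\sum_{m\mid k}(-1)^{e/m}\Eu_{V_1^m}(C).
\]
\item[(iii)] For any $h$, the function $n_h-(-1)^{e+h-1}\Eu_{V_h}$ on $\Lambda$ is an integer combination of the functions $\Eu_Z$, where $Z$ runs over the components of the $V_j^m$ with $m\ge 2$ and $1\le j\le h$.
\end{enumerate}
\end{thma}

For instance, Equation (\ref{eq:main}) holds in every genus for every plane curve of prime degree.

Theorem A is the numerical form of a statement about characteristic cycles. For an irreducible closed $Z\subset\Lambda$, let $\mu_Z(P_i)$ be the multiplicity of the conormal variety $T_Z^*\Lambda$ in the characteristic cycle of $P_i$, and put $c_Z=\sum_i\mu_Z(P_i)\,y^i$.

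\begin{thmap}
We have $c_Z=0$ unless $Z$ is a component of some $V_h^m$. For such a component,
\[
c_Z=\begin{cases}
z^{2h} & \text{if } m=1 \text{ or } h=1,\\
0 & \text{if } m\ge 2 \text{ and } h=0.
\end{cases}
\]
If $m\ge2$ and $h\ge 2$, then $c_Z\in z^{2h}\ZZ[z^2]$, and $c_Z\ne 0$ in the del Pezzo and Hitchin cases.
\end{thmap}

Thus in the two main examples the singular support of $R\pi_*\QQ$ is determined exactly, and no locus of reducible curves contributes a component to it. We do not have a general formula for $c_Z$ when both $m$ and $h$ are at least $2$.

As in the work of Migliorini and Shende \cite{MS2}, we approach characteristic cycles through the critical points of $\pi$. Call $(C,\ell)$ a \emph{test pair} for $Z$ if $C$ is a general point of $Z$, and $\ell$ is a holomorphic function near $C$ such that $\ell(C)=0$, the covector $d\ell(C)$ is general in the conormal space of $Z$ at $C$, and the critical point $C$ of $\ell|_Z$ is nondegenerate.

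\begin{thmb}
Let $(C,\ell)$ be a test pair for $Z$, and let $J$ be the set of critical points of $\ell\circ\pi$ in $M_C$.
\begin{enumerate}
\item[(i)] $J$ is nonempty if and only if $Z$ is a component of some $V_h^m$ with $m=1$ or $h\ge 1$.
\item[(ii)] If $Z$ is a component of $V_h^m$ with $m=1$ or $h=1$, then $J$ is isomorphic to the Jacobian of the normalization of $C_{\mathrm{red}}$. The function $\ell\circ\pi$ is Morse--Bott along $J$, and the normal bundle of $J$ in $M$ has trivial determinant.
\end{enumerate}
\end{thmb}

The proof runs as follows. A covector at $C$ is a class in $\HH^1(K|_C)$. It extends to the class of a $K$-torsor near $C$, which is a Calabi--Yau three-fold, and the critical points are the sheaves which lift to this three-fold. For a general conormal vector, all branches of $C$ are pulled apart in the lift. A stable sheaf is then confined to a single smooth curve.

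Linear functions on the Hitchin base and their vanishing cycles were used by Maulik and Shen \cite{MSh1}. Kinjo and Masuda \cite{KM} presented moduli of sheaves on local curves as critical loci by viewing the three-fold as a torsor. The separation of curves by a generic deformation of a three-fold is familiar from Ionel and Parker \cite{IP} and Pardon \cite{Pa}. For reduced curves, Theorem A is close to a combination of \cite{GS} with \cite{MSV}; its content lies in the non-reduced case. There the nearest earlier results we know are the rank two calculations of Davison and Koseki \cite{DK} and Xing \cite{X}, and Zhao's comparison with stable pairs \cite{Z}.

Section \ref{sec:background} collects standard facts. Section \ref{sec:proofA} deduces Theorems A and A' from Theorem B, which is proved in Section \ref{sec:critical}. Examples are given in Section \ref{sec:examples}, and consequences for curve counting in Section \ref{sec:bps}.

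\section{Background}\label{sec:background}

We normalize vanishing cycles so that they preserve perversity, and use the following facts \cite{KS,G,BDK}. Let $P$ be a perverse sheaf on $\Lambda$.
\begin{itemize}
\item If $(C,\ell)$ is a test pair for $Z$, then the graph of $d\ell$ is transverse to $T_Z^*\Lambda$ at $d\ell(C)$. Near $C$, the sheaf $\phi_\ell P$ is a skyscraper of rank $\mu_Z(P)$ in degree zero.
\item The numbers $\mu_Z(P)$ are unchanged by Verdier duality.
\item For every $C\in\Lambda$, we have $\chi(P|_C)=\sum_Z(-1)^{\dim Z}\mu_Z(P)\Eu_Z(C)$.
\end{itemize}
The function $\Eu_Z$ vanishes off $Z$. For a reducible variety it is the sum over the components.

\begin{proposition}\label{prop:morse}
Let $(C,\ell)$ be a test pair for $Z$. Let $\Delta$ be a small ball about $C$, and for small $\eta\neq 0$ put $Y=\pi^{-1}(\Delta)$ and $Y'=\pi^{-1}(\Delta\cap\ell^{-1}(\eta))$. Then
\[
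c_Z=\sum_i y^i\dim\HH^i\big(M_C,\phi_{\ell\circ\pi}\QQ[d]\big)=\sum_i y^i\dim\HH^{i+d}(Y,Y').
\]
Moreover $c_Z\in\ZZ[z^2]$, and we have an equality of functions on $\Lambda$
\begin{equation}\label{eq:index}
\sum_h n_h\,z^{2h}=\sum_Z(-1)^{\dim Z}c_Z\Eu_Z .
\end{equation}
\end{proposition}
\begin{proof}
The functor $\phi_\ell$ commutes with perverse cohomology and with proper direct image. This gives the formulas for $c_Z$. Since $P_i$ is dual to $P_{-i}$, the Laurent polynomial $c_Z$ is invariant under $y\mapsto y^{-1}$, so is a polynomial in $z^2=y+2+y^{-1}$. Equation (\ref{eq:index}) is the third fact above.
\end{proof}

A pure one-dimensional sheaf $F$ with $\chi(F)=1$ is stable, for any polarization, exactly when every proper subsheaf has $\chi\le 0$. Equivalently, every nonzero quotient has $\chi\ge 1$. The fine moduli space $M$ and the projective map $\pi$ are obtained by base change from a projective compactification of $S$ \cite{Si,LP}.

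\begin{lemma}\label{lem:hom}
For $F\in M$ we have $\Hom(F,F\otimes K)=0$. Hence $M$ is smooth of dimension $C^2+1$.
\end{lemma}
\begin{proof}
The image $Q$ of a nonzero map has $\chi(Q)\ge 1$. By $(*)$, the subsheaf $Q\otimes K^{-1}\subset F$ has $\chi\ge 2$, which is impossible. Thus $\Ext^2(F,F)=0$ by Serre duality, and $\dim\Ext^1(F,F)=1-\chi(F,F)=1+C^2$.
\end{proof}

By Serre duality, $T_C^*\Lambda=\HH^0(\oO_C(C))^*=\HH^1(K|_C)$. Write $C=\sum m_iD_i$, where the $D_i$ are distinct integral curves, of geometric genus $h_i$, and put $e_i=-K\cdot D_i$. Let $\nu:\Sigma=\coprod\Sigma_i\to S$ be the normalization of $C_{\mathrm{red}}$. We define
\[
A_C=\ker\big(\nu^*:\HH^1(K|_C)\to\HH^1(\Sigma,\nu^*K)\big).
\]
The map $\nu^*$ is onto, since the underlying map of sheaves on $C$ has a cokernel of finite length. As $\HH^0(\nu^*K)=0$, we find
\begin{equation}\label{eq:codim}
\operatorname{codim}A_C=\sum_i(e_i+h_i-1).
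\end{equation}

The next lemma is classical \cite{AC,DH}; see \cite[\S\S 2--3]{DS} for an account of the ingredients.

\begin{lemma}\label{lem:severi}
Let $W$ be a component of the locus of integral curves on $S$ with geometric genus $h$ and anticanonical degree $e'>0$, and let $D\in W$ be general. Then $\dim W=e'+h-1$, and $T_DW$ is the annihilator of $A_D$. If $e'\ge 2$, the normalization of $D$ is immersed.
\end{lemma}
\begin{proof}
Deforming the normalization map $\nu$ gives $\dim W\ge e'+h-1$. On the other hand $T_DW$ consists of sections of $\oO_D(D)$ lying in the conductor ideal. These form the space $\HH^0(\omega_\Sigma\otimes\nu^*K^{-1})$, which is the annihilator of $A_D$ and has dimension $e'+h-1$. So equality holds. By \cite{AC}, the sections in $T_DW$ also vanish on the ramification divisor of $\nu$. For $e'\ge2$ the bundle $\omega_\Sigma\otimes\nu^*K^{-1}$ is globally generated, so this divisor is empty.
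\end{proof}

\begin{corollary}\label{cor:conormal}
Let $Z$ be a component of $V_h^m$, and let $C=mD$ be a general point of $Z$. Then $\dim Z=e/m+h-1$, the conormal space of $Z$ at $C$ is $A_C$, and $\nu$ is an immersion.
\end{corollary}
\begin{proof}
If $f$ is an equation of $D$, the differential of $D\mapsto mD$ is multiplication by $mf^{m-1}$. It is injective, and its transpose is $m$ times the restriction $\HH^1(K|_C)\to\HH^1(K|_D)$. Now apply Lemma \ref{lem:severi}, and $(*)$ if $e/m=1$.
\end{proof}

\section{The proof of Theorem A}\label{sec:proofA}

In this section we assume Theorem B. Two further facts are needed for multiple curves of higher genus. The first is a topological version of Ng\^o's freeness argument \cite[\S 7]{N}.

\begin{proposition}\label{prop:free}
If $Z$ is a component of $V_h^m$, then $z^{2h}$ divides $c_Z$.
\end{proposition}
\begin{proof}
Keep the notation of Proposition \ref{prop:morse}, with $C=mD$. Choose a classical neighborhood $U\subset S$ which deformation retracts onto $D$, and take $\Delta$ so small that its members lie in $U$. Tensoring with flat line bundles on $U$ preserves supports and stability. So the compact torus $\HH^1(D,\RR/\ZZ)$ acts continuously on the pair $(Y,Y')$. Choose a subtorus $\TT$ mapping isomorphically to $\HH^1(\Sigma,\RR/\ZZ)=\Pic^0(\Sigma)$.

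We claim that for each connected component $Y_0$ of $Y$, an orbit map $o:\TT\to Y_0$ is surjective on rational cohomology. The kernel of $\Pic^0(C)\to\Pic^0(\Sigma)$ is connected, commutative and affine \cite[\S 9.2]{BLR}. By Borel's theorem it fixes a point $F$ of the projective variety $Y_0\cap M_C$. The orbit map of $F$ is then an algebraic map $o:\Pic^0(\Sigma)\to M$. If $F\otimes T\cong F$, then $\nu^*T$ preserves the nonzero vector bundle $\nu^*F/\text{torsion}$. Taking determinants, we see that the order of $\nu^*T$ divides the rank of this bundle. So $o$ is finite, and an ample class $\omega$ on $M$ pulls back to a nondegenerate alternating form on $\HH_1(\TT)$.

Pull $\omega$ back along the action $\TT\times Y_0\to Y_0$. Its middle K\"unneth component is a map $\HH_1(\TT)\to\HH^1(Y_0)$, whose composite with $o^*$ is, up to sign, the form $o^*\omega$. Thus $o^*$ is onto in degree one, and hence in all degrees.

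The Leray--Hirsch theorem for the Borel construction now gives
\[
\HH^*(Y,Y')\cong\HH^*_\TT(Y,Y')\otimes\HH^*(\TT).
\]
So $(1+y)^{2h}=y^hz^{2h}$ divides $c_Z$.
\end{proof}

\begin{proposition}\label{prop:nonzero}
In the del Pezzo and Hitchin cases, let $\xi\in T_C^*\Lambda$ be a covector whose pullback vanishes at some $F\in M_C$. Then $\xi$ lies in the singular support of $P_0$.
\end{proposition}
\begin{proof}
We first check that the canonical bundle $K_M$ is pulled back from $\Lambda$. Let $\fF$ be a universal sheaf and $p$ the projection to $M$, so that $K_M=\det Rp_*R\sHom(\fF,\fF)$.

A del Pezzo surface has a full exceptional collection, so we may write $[\fF]=\sum a_j\boxtimes w_j$ in $K$-theory. Then $K_M=\bigotimes_j(\det w_j)^{\chi(F,a_j)-\chi(a_j,F)}$. By Riemann--Roch the exponent is $-e\rk a_j$. Thus $K_M=(\det\fF|_{\{x\}\times M})^{-e}=\pi^*\oO(-e)$, where $x\in S$ is any point. In the Hitchin case, let $\eE$ be the vector bundle underlying the universal Higgs bundle. Then $K_M$ is the ratio of $\det Rp_*\sEnd\,\eE$ and $\det Rp_*(\sEnd\,\eE\otimes L)$. Writing $L$ as a divisor exhibits this ratio as a product of powers of bundles $\det\sEnd(\eE_x)$, which are trivial.

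Let $q:M\times_\Lambda T^*\Lambda\to T^*\Lambda$ be the projection. On its source, $d\pi$ defines a section $\sigma$ of the pullback of $\Omega^1_M$. Let $\mathcal{K}=(\Omega_M^\bullet,\sigma\wedge)$ be the Koszul complex, placed in degrees $-d,\dots,0$. We use Laumon's formula \cite{La} together with Saito's strictness theorem \cite[5.3.1]{Sa}, as in \cite{PS}. They say that $R^0q_*\mathcal{K}$ is, up to a line bundle, the associated graded of the Hodge filtration on the $\mathcal{D}$-module corresponding to $P_0$. Its support is therefore the singular support of $P_0$.

Since $\sigma$ vanishes at $x=(F,\xi)$, there are maps of complexes $K_M\to\mathcal{K}\to K_M|_x$ whose composite is evaluation at $x$. Take a generator of $K_M$ over the preimage of a neighborhood of $C$. It gives a germ of a section of $R^0q_*\mathcal{K}$ at $\xi$ with nonzero image in $K_M|_x$. So this germ is nonzero.
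\end{proof}

\begin{proof}[Proof of Theorem A']
Take a test pair for $Z$. If $J$ is empty then $c_Z=0$ by Proposition \ref{prop:morse}. So both vanishing statements follow from Theorem B(i).

Let $Z$ be a component of $V_h^m$ with $m=1$ or $h=1$. By Theorem B(ii), near $M_C$ we have $\phi_{\ell\circ\pi}\QQ[d]=\mathcal{L}[h]$, where $\mathcal{L}$ is the local system on $J$ of orientations of the vanishing spheres. The Hessian is a nondegenerate quadratic form on the normal bundle, and $\mathcal{L}$ corresponds to the double cover of unit vectors in the determinant of this bundle. A holomorphic generator of the determinant has constant square, because $J$ is compact and connected. So the cover is trivial, $\mathcal{L}=\QQ$, and $c_Z=y^{-h}(1+y)^{2h}=z^{2h}$.

For $m,h\ge2$, the divisibility is Proposition \ref{prop:free}. In the del Pezzo and Hitchin cases, Theorem B(i) and Proposition \ref{prop:nonzero} show that $T_Z^*\Lambda$ lies in the singular support of $P_0$. So $\mu_Z(P_0)>0$.
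\end{proof}

\begin{proof}[Proof of Theorem A]
Substitute Theorem A' and the dimensions of Corollary \ref{cor:conormal} into Equation (\ref{eq:index}), and compare coefficients of $z^{2h}$. This gives (iii). A limit of divisors $mD$ is again divisible by $m$, so $C$ can lie on $V_h^m$ only when $m\mid k$. This gives (i) and, using Equation (\ref{eq:zero}), also (ii).
\end{proof}

\section{Critical points and canonical torsors}\label{sec:critical}

Let $R$ be $\CC$ or $\CC[\epsilon]/\epsilon^2$. Let $F$ be an $R$-point of $M$, with support $C\subset S_R$. Then $T_M\otimes R=\Ext^1(F,F)$ and $T_\Lambda\otimes R=\HH^0(\oO_C(C))$. As $R$ is self-injective, Serre duality identifies their duals with $\Ext^1(F,F\otimes K)$ and $\HH^1(K|_C)$.

\begin{lemma}\label{lem:differential}
The pullback of $\xi\in\HH^1(K|_C)$ vanishes at $F$ if and only if $\xi\cdot\mathrm{id}_F=0$ in $\HH^1(\sHom(F,F\otimes K))$.
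\end{lemma}
\begin{proof}
Choose a locally free resolution $\alpha:W_1\to W_0$ of $F$, so that $C$ is cut out by $\det\alpha$. There is a map of complexes
\[
u:[\oO(-C)\to\oO]\longrightarrow\sHom^\bullet(W_\bullet,W_\bullet)=R\sHom(F,F),
\]
given by the adjugate $\adj\alpha$ in degree $-1$ and by the identity in degree $0$. The target is self-dual by the trace pairing, so the dual of $u$ is a map $R\sHom(F,F)\to\oO_C(C)[-1]$. In degree one it sends $\alpha'$ to $\pm\operatorname{tr}(\adj(\alpha)\alpha')$, which is the derivative of the determinant. It therefore induces $\pm d\pi$ on first hypercohomology. By Serre duality, the transpose of $\pm d\pi$ is the map $\HH^1(K|_C)\to\Ext^1(F,F\otimes K)$ induced by $u$. This is $\xi\mapsto\xi\cdot\mathrm{id}_F$, followed by the injection $\HH^1(\sHom(F,F\otimes K))\to\Ext^1(F,F\otimes K)$.
\end{proof}

Let $S^\circ\subset S$ be the complement of a point not on $C$. It is not complete, so coherent sheaves on it have no $\HH^2$, by Lichtenbaum's theorem \cite{H}. Hence any $\xi\in\HH^1(K|_C)$ extends to a class in $\HH^1(S^\circ_R,K)$. For $R=\CC[\epsilon]/\epsilon^2$ the extension may be prescribed modulo $\epsilon$, since the error is $\epsilon$ times a class on the closed fibre, which extends in turn. Let
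\[
\rho:X\to S^\circ_R
\]
be the $K$-torsor defined by an extension. A \emph{lift} of $F$ is a sheaf $G$ on $X$ with $\rho_*G=F$.

\begin{corollary}\label{cor:lift}
The pullback of $\xi$ vanishes at $F$ if and only if $F$ has a lift to $X$. The lift is unique.
\end{corollary}
\begin{proof}
Represent the extension by a \v{C}ech cocycle $\xi_{ij}$ on an affine cover $\{U_i\}$. Then $X$ is glued from the total spaces of the $K|_{U_i}$ by the translations $\xi_{ij}$. So a lift is a collection of maps $\varphi_i:F|_{U_i}\to (F\otimes K)|_{U_i}$ with $\varphi_i-\varphi_j=\xi_{ij}\cdot\mathrm{id}_F$. Existence follows from Lemma \ref{lem:differential}, and uniqueness from Lemma \ref{lem:hom}.
\end{proof}

From now on $R=\CC$ unless we say otherwise.

\begin{lemma}\label{lem:separate}
If some $F\in M_C$ lifts to $X$, then $\xi\in A_C$. If $\xi\in A_C$, then $\nu$ lifts uniquely to a map $s:\Sigma\to X$, and the lift of any $F\in M_C$ has set-theoretic support $s(\Sigma)$. For general $\xi\in A_C$, the map $s$ is a closed embedding.
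\end{lemma}
\begin{proof}
The support of a lift is finite over $C$, maps onto $C_{\mathrm{red}}$, and has no isolated points. Let $\Gamma$ be the normalization of one of its components, lying over $D_i$. The pullback of $X$ to $\Gamma$ has a section, so $\xi$ pulls back to zero on $\Gamma$. Taking the trace along $\Gamma\to\Sigma_i$ shows that $\nu^*\xi$ vanishes on $\Sigma_i$. Every $i$ occurs, so $\xi\in A_C$.

If $\xi\in A_C$, the torsor $\nu^*X$ has a section $s$. It is unique since $\nu^*K$ has negative degree on each $\Sigma_i$. The same uniqueness on $\Gamma$ shows that $\Gamma\to X$ factors through $s$.

For the last statement put $Q=(\nu_*\oO_\Sigma/\oO_{C_{\mathrm{red}}})\otimes K$. The connecting map identifies $\HH^0(Q)$ with $A_{C_{\mathrm{red}}}$. The restriction $\HH^1(K|_C)\to\HH^1(K|_{C_{\mathrm{red}}})$ is onto, so we get a linear surjection $A_C\to\HH^0(Q)$. To interpret it, trivialize $X$ and $K$ near a singular point $x$ of $C_{\mathrm{red}}$. Then $s$ is the graph of a function $t\in(\nu_*\oO_\Sigma)_x$, and the image of $\xi$ in $Q_x$ is the class of $\pm t$.

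If $a\ne b$ lie over $x$, then $t(a)-t(b)$ is a well defined nonzero linear form on $Q_x$. If $d\nu$ vanishes at $a$, then so is $dt(a)$. A general $\xi$ avoids the kernels of these finitely many forms, and then $s$ is an injective immersion.
\end{proof}

\begin{lemma}\label{lem:stable}
Let $C=mD$ with $D$ integral, and let $E$ be a vector bundle on $\Sigma$ of rank $m$ with $\chi(E)=1$. Then $\nu_*E$ lies in $M_C$ if and only if $E$ is stable.
\end{lemma}
\begin{proof}
A destabilizing subsheaf of $E$ pushes forward to one of $\nu_*E$. Conversely, let $E$ be stable and let $F'\subset\nu_*E$ be a proper subsheaf. If $F'$ has rank $m$ on $D$, then $\chi(F')<1$. Otherwise $F'$ has finite colength in $\nu_*E'$ for a subbundle $E'\subset E$ of smaller rank, so $\chi(F')\le\chi(E')\le0$.
\end{proof}

\begin{proof}[Proof of Theorem B(i)]
Suppose $J$ is nonempty, and write $C=\sum m_iD_i$. By Corollary \ref{cor:lift} and Lemma \ref{lem:separate}, the conormal space of $Z$ at $C$ is contained in $A_C$. So $\dim Z\ge\sum(e_i+h_i-1)$ by Equation (\ref{eq:codim}). As $C$ is general in $Z$, Lemma \ref{lem:severi} applied to each $D_i$ gives the opposite inequality. Therefore the conormal space is all of $A_C$, and $\xi=d\ell(C)$ is general in $A_C$.

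By Lemma \ref{lem:separate}, the lift of any $F\in J$ is then supported on the disjoint union of the curves $s(\Sigma_i)$. But $F$ is indecomposable. So $C=mD$ with $D$ integral, say of geometric genus $h$. Thus $Z\subset V_h^m$, and $Z$ is a component since $\dim Z=e/m+h-1$.

Conversely, let $Z$ be a component of $V_h^m$ with $m=1$ or $h\ge1$. Then $\Sigma$ carries a stable bundle $E$ of rank $m$ with $\chi(E)=1$; for $h=1$ see \cite{At}. We have $\xi\in A_C$ by Corollary \ref{cor:conormal}, so $s_*E$ is a lift of $\nu_*E$. Hence $\nu_*E\in J$.

It remains to exclude the case $m\ge2$, $h=0$. We do so in Corollary \ref{cor:J}.
\end{proof}

For the rest of the section, $Z$ is a component of $V_h^m$ and $C=mD$ is a general point of $Z$. The immersion $\nu$ has normal bundle $N_\nu=\omega_\Sigma\otimes\nu^*K^{-1}$. For $\xi\in A_C$, the normal bundle $N$ of $s$ is an extension
\begin{equation}\label{eq:normal}
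0\to\nu^*K\to N\to N_\nu\to0 .
\end{equation}
In particular $\chi(N)=0$.

\begin{lemma}\label{lem:rigid}
A general $\xi\in A_C$ has an extension to $S^\circ$ such that $\HH^0(N\otimes T)=0$ for every line bundle $T$ on $\Sigma$ with $T^m\cong\oO_\Sigma$.
\end{lemma}
\begin{proof}
Let $\tilde{A}\subset\HH^1(S^\circ,K)$ be the preimage of $A_C$. For a class $\{\xi_{ij}\}$ in $\tilde{A}$, the map $s$ is given by local sections $s_i$ of $\nu^*K$ with $s_i-s_j=\nu^*\xi_{ij}$. Analytically locally on $\Sigma$, extend $s_i$ to a section $\tilde{s}_i$ of $K$ near the corresponding branch of $D$. The graphs of the $\tilde{s}_i$ split Sequence (\ref{eq:normal}). So its extension class is represented by the normal derivatives of $\tilde{s}_i-\tilde{s}_j-\xi_{ij}$, and defines a linear map
\[
\tilde{A}\to\HH^1(\nu^*K\otimes N_\nu^{-1})=\HH^0(N_\nu^2)^* .
\]
If the $\xi_{ij}$ vanish on $D$ we may take $\tilde{s}_i=0$. So on classes coming from $\HH^1(S^\circ,K(-D))$, this map is induced up to sign by the normal derivative $K(-D)\to\nu_*(\nu^*K\otimes N_\nu^{-1})$. The latter has a cokernel of finite length, and $\HH^2$ vanishes on $S^\circ$. Hence the linear map is onto. Some finite dimensional subspace of $\tilde{A}$ surjects both onto $A_C$ and onto $\HH^0(N_\nu^2)^*$. It therefore suffices to prove the vanishing for each $T$ and a general extension class $\kappa$.

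The space $\HH^0(N\otimes T)$ is the kernel of the connecting map of Sequence (\ref{eq:normal}) twisted by $T$. By Serre duality this map is the pairing
\[
\HH^0(N_\nu\otimes T)\times\HH^0(N_\nu\otimes T^{-1})\to\CC,\qquad(u,v)\mapsto\kappa(uv).
\]
Both spaces have dimension $n=e/m+h-1$. Evaluation at $n$ general points of $\Sigma$ identifies each with $\CC^n$. If $\kappa$ is the sum of the evaluations at these points, the pairing is nondegenerate. So it is nondegenerate for general $\kappa$.
\end{proof}

We fix a general $\xi\in A_C$ and such an extension, and regard $\Sigma$ as a curve in $X$.

\begin{lemma}\label{lem:thick}
Suppose $N^*$ is an iterated extension of line bundles of non-negative degree. Then the lift $G$ of any $F\in M_C$ is annihilated by the ideal $I$ of $\Sigma$.
\end{lemma}
\begin{proof}
Compare \cite{Ka} for rational curves. Suppose $I^jG\ne0$ and $I^{j+1}G=0$, with $j\ge1$. Then $I^jG$ is a quotient of $(G/IG)\otimes\operatorname{Sym}^jN^*$. So it is an iterated extension of quotients of sheaves $(G/IG)\otimes T$, where $T$ is a line bundle of degree $\ge0$. Every nonzero quotient of $G$ has $\chi\ge1$, and tensoring with $T$ does not lower $\chi$. Thus $\chi(I^jG)\ge1$. But $\rho_*(I^jG)$ is a proper subsheaf of $F$, a contradiction.
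\end{proof}

\begin{corollary}\label{cor:J}
If $m=1$ or $h\le1$, then $J$ consists of the sheaves $\nu_*E$, where $E$ is a stable bundle on $\Sigma$ of rank $m$ with $\chi(E)=1$. In particular $J$ is empty if $m\ge2$ and $h=0$.
\end{corollary}
\begin{proof}
By Lemma \ref{lem:stable}, it suffices to show that every lift $G$ is annihilated by $I$; being pure, it is then a vector bundle of rank $m$ on $\Sigma$. If $m=1$, the subsheaf $IG$ has finite support, so vanishes. If $h=0$, then $\HH^0(N)=0$ forces $N=\oO(-1)^{\oplus2}$. If $h=1$, it forces $N$ to be semistable of degree zero, and hence an extension of line bundles of degree zero \cite{At}. In both cases Lemma \ref{lem:thick} applies. Finally, $\PP^1$ has no stable bundles of rank $\ge2$.
\end{proof}

\begin{proof}[Proof of Theorem B(ii)]
Let $m=1$ or $h=1$. The bundles $E$ of Corollary \ref{cor:J} have a fine moduli space, which the determinant identifies with a component of $\Pic(\Sigma)$. Moreover $\sEnd\,E$ is a direct sum of $m$-torsion line bundles. Both facts are clear for $m=1$, and are due to Atiyah \cite{At} for $h=1$. By Lemma \ref{lem:rigid},
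\begin{equation}\label{eq:vanish}
\HH^0(\sEnd\,E\otimes N)=0,\qquad\HH^1(N)=0.
\end{equation}
Lifts are unique over $\CC$ and over $\CC[\epsilon]/\epsilon^2$, so the map $E\mapsto\nu_*E$ is injective on points and on tangent vectors. It thus identifies the moduli space with the reduced variety $J$.

\medskip
\emph{The Hessian.} Let $R=\CC[\epsilon]/\epsilon^2$, and let $F_R$ be a tangent vector at $F=\nu_*E$ in the kernel of the Hessian of $\ell\circ\pi$. We must show it is tangent to $J$. Let $C_R$ be its support, and put $\xi_R=d\ell(C_R)$. The pullback of $\xi_R$ vanishes at $F_R$. Extend $\xi_R$ to the class of a torsor $X_R$ deforming $X$. By Corollary \ref{cor:lift}, $F_R$ has a lift $G_R$ to $X_R$.

Since $\HH^1(N)=0$, the curve $\Sigma$ extends to a flat family $\Sigma_R\subset X_R$. Its ideal carries $G_R$ into $\epsilon G_R\cong E$, and so defines a map $N^*\otimes E\to E$. This map is zero by Equation (\ref{eq:vanish}). Therefore $G_R$ is a vector bundle $E_R$ on $\Sigma_R$. Let $\nu_R:\Sigma_R\to S_R$ be the projection. Then $C_R$ is $m$ times the Fitting support of $\nu_{R*}\oO$. Also $\nu_R^*\xi_R=0$, because $\nu_R^*X_R$ has a section.

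As $\HH^1(N_\nu)=0$, the deformations of the map $\nu$, with varying source, form a smooth germ $B$ of dimension $e/m+h-1$. Sending $\nu'$ to $m$ times the Fitting support of $\nu'_*\oO$ gives a map $B\to V_h^m\subset\Lambda$. Its differential is injective, since a nonzero normal vector field moves $D$ to first order near a general point. By Corollary \ref{cor:conormal}, this map identifies $B$ with the germ of $Z$ at $C$. By the same corollary, $T_Z^*\Lambda$ is there the kernel of the surjection of vector bundles with fibres $\HH^1(K|_{C'})\to\HH^1(\nu'^*K)$. The formation of these bundles commutes with base change.

Thus $(C_R,\xi_R)$ is an $R$-point of $T_Z^*\Lambda$. It is also an $R$-point of the graph of $d\ell$. By transversality it is constant. Hence $\nu_R$ is the trivial deformation, and $F_R=\nu_*E_R$ is tangent to $J$. So $\ell\circ\pi$ is Morse--Bott along $J$.

\medskip
\emph{The determinant.} The tangent bundle of $J$ is trivial, so we must show that $K_M|_J$ is trivial. Let $\eE$ be a universal bundle on $\Sigma\times J$, put $\fF=\nu_*\eE$, and let $p$ denote projection to $J$. Then $K_M|_J=\det Rp_*R\sHom(\fF,\fF)$. Analytically locally, $\fF$ is a direct sum of vector bundles on the smooth branches of $D$. It follows that
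\[
\sHom(\fF,\fF)=\nu_*\sEnd\,\eE,\qquad
\sExt^1(\fF,\fF)=\nu_*(\sEnd\,\eE\otimes N_\nu)\oplus\bigoplus_{(a,b)}Q_{ab},
\]
and that the higher $\sExt$ sheaves vanish. Here $(a,b)$ runs over ordered pairs of distinct points with $\nu(a)=\nu(b)$. The sheaf $Q_{ab}$ is supported on $\{\nu(a)\}\times J$. It is an iterated extension of $i_{ab}$ copies of $\sHom(\eE_a,\eE_b)$, where $i_{ab}$ is the intersection number of the two branches.

Since $i_{ab}=i_{ba}$, the determinants of $p_*Q_{ab}$ and $p_*Q_{ba}$ cancel. There remains the ratio of $\det Rp_*\sEnd\,\eE$ and $\det Rp_*(\sEnd\,\eE\otimes N_\nu)$. Writing $N_\nu$ as a divisor, we see that it is a product of powers of the trivial bundles $\det\sEnd(\eE_a)$, for $a\in\Sigma$.
\end{proof}

\section{Examples}\label{sec:examples}

\begin{example}
For plane cubics, $M$ is the universal curve \cite{LP} and $V_0$ is the discriminant, of degree $12$. Theorem A gives $\Eu_{V_0}(C)=\chi(C)$, which is $2$ at a triple line. A general pencil $x^3+tf$ has only four other singular members, one for each solution of $f_y=f_z=0$. So the multiplicity of $V_0$ at the triple line is $8$. This discrepancy was observed by Aluffi; see \cite[Remark 49]{GS}.
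\end{example}

\begin{remark}
The theorem of \cite{S} is stated with multiplicities rather than Euler obstructions. The example shows that this form cannot extend to non-reduced curves. Care is needed for reduced curves too. The transversality lemma of \cite[\S 4]{S} asks for a $k$-dimensional space of functions surjecting onto $\oO/I$ for every ideal $I$ of colength $k$. At a singular point no such space exists for $k=2$: it would contain a nonzero function vanishing at the point, and such a function lies in some ideal of colength $2$. Our proofs use neither that lemma nor the results deduced from it.
\end{remark}

\begin{example}
Let $S$ be a general del Pezzo surface of degree one, and $\Lambda=|-2K|=\PP^3$. This system presents $S$ as a double cover of a quadric cone, branched at the vertex and along a smooth sextic curve $\Gamma$ of genus four. The surface $V_1$ consists of the planes tangent to $\Gamma$. The planes through the vertex give a second surface of singular curves. Its general member is reducible, so it does not appear in the characteristic cycles. The locus $V_1^2$ of double anticanonical curves is a $\PP^1$.

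The incidence variety $\{(x,H)\mid x\in\Gamma\cap H\}$ is a $\PP^2$-bundle over $\Gamma$. Its projection to $\Lambda$ is finite of degree six and simply branched along $V_1$, and the nonzero covectors with a critical point lie in $T^*_{V_1}\Lambda$. The index formula gives $\#(\Gamma\cap H)=6-\Eu_{V_1}(H)$. Hence $\int\Eu_{V_1}d\chi=6\cdot4-3\chi(\Gamma)=42$, and by Theorem A,
\[
\int_\Lambda n_1\,d\chi=42-\chi(\PP^1)=40.
\]
The other classes of anticanonical degree two and positive arithmetic genus are the $240$ classes $-K+E$, with $E$ a line. Each contributes $\chi(\PP^2)=3$. The total is $760$, the genus one invariant in degree two listed by Katz, Klemm and Vafa \cite{KKV}. Without the term for double curves it would be $762$.
\end{example}

\begin{example}
Take the Hitchin case with $r=2$, $g\ge2$ and $L$ general. The only locus of multiple curves is the space $Z$ of doubled sections. Its coefficient $c_Z$ is given by the vanishing cycles of a general linear function on the traceless Hitchin base. Extending \cite{DK}, Xing \cite[Theorem 1 and (2.2)]{X} has computed these:
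\[
c_Z=z^{4g-2}\big((4+2z)^{g-1}+(4-2z)^{g-1}\big)-\tfrac12z^{2g}\big(z^{2g-2}+(4-z^2)^{g-1}\big).
\]
Together with Theorem A', this makes the characteristic cycles in rank two entirely explicit. The coefficient of $z^{2g}$ is $-2^{2g-3}$, so the divisibility in Theorem A' cannot be improved in general.
\end{example}

\section{BPS numbers}\label{sec:bps}

Consider the del Pezzo case, with $\Lambda=|\beta|$. Stable one-dimensional sheaves on the Calabi--Yau three-fold $\mathrm{Tot}(K)$ lie on its zero section. Its Gopakumar--Vafa invariants in the sense of \cite{MT} are therefore $n_{h,\beta}=\int_\Lambda n_h\,d\chi$. For $\PP^2$ and $\PP^1\times\PP^1$, Zhao \cite{Z} shows that the same local and global numbers arise from stable pairs. On these surfaces Theorem A thus describes the local stable pairs invariants of \cite{PT}, which were the subject of Pandharipande's question.

The invariants of an integral curve vanish below its geometric genus \cite[Appendix B]{PT}. Theorem A gives the corresponding statement for other cycles.

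\begin{corollary}
Suppose $C$ is not a multiple of another curve, or $h=0$. Then $n_h(C)=0$ unless $C$ is a limit of integral curves of geometric genus $h$.
\end{corollary}
\begin{proof}
The function $\Eu_{V_h}$ is supported on $V_h$.
\end{proof}

\begin{corollary}
Suppose that $\beta$ is primitive, or that $S=\PP^2$ and the degree of $\beta$ is a prime or $4$, or that $h=0$. Then $(-1)^{e+h-1}n_{h,\beta}$ is the degree of the zero-dimensional Chern--Mather class of $V_h$.
\end{corollary}
\begin{proof}
In each case there are no components $Z$ as in Theorem A(iii); for $\PP^2$ this is because lines and conics are rational. So Equation (\ref{eq:main}) holds on all of $\Lambda$. By MacPherson's theorem \cite{Mac}, $\int\Eu_{V_h}d\chi$ is the stated degree.
\end{proof}

The proof also shows where the curves are. The torsors $X$ of Section \ref{sec:critical} have trivial canonical bundle, and are deformations of $\mathrm{Tot}(K|_{S^\circ})$. By Lemmas \ref{lem:separate} and \ref{lem:rigid}, a general point of $T^*_{V_h}\Lambda$ gives such a three-fold together with a smooth, infinitesimally rigid curve of genus $h$ inside it. By Theorem B, this curve contributes the cohomology of its Jacobian. The Euler obstruction $\Eu_{V_h}(C)$ is, up to sign, the local intersection number at $C$ of this family of rigid curves with the zero section of $T^*\Lambda$, along which the three-fold is undeformed.

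\end{document}
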